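\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cP}{\mathcal P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\begin{document}

\title[Injective semisimple groups and lattices]{A characterization of injective semisimple groups and lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine which semisimple Lie groups, which of their uniform lattices, and which uniform lattices of Euclidean buildings act geometrically on an injective metric space. The answer depends only on the Weyl group. In particular, uniform lattices in $\SL_3(\R)$ and groups acting geometrically on thick $\tilde A_2$ buildings admit no such action, and so they are not virtually Helly.
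\end{abstract}

\maketitle

\section{Introduction}

Injective metric spaces provide a notion of nonpositive curvature that is modeled on the sup norm. Many groups act geometrically on them: hyperbolic groups \cite{Lang}, Helly groups, among which the cocompactly cubulated ones \cite{CCGHO}, and mapping class groups \cite{HHP}.

For the oldest examples of nonpositive curvature, symmetric spaces and Euclidean buildings, the picture has been incomplete. Haettel \cite{Haettel1,Haettel2} constructed such actions for most classical groups, and proved that $\SL_n$ over a local field has none if $n=3$ or $n\geq5$. This leaves open the exceptional Lie groups. It also leaves open whether a uniform lattice can have an action when the ambient group has none. In this paper we answer both questions.

We begin with the terminology. A metric space is \emph{coarsely injective}, with constant $\delta\geq 0$, if for every family of points $x_j$ and radii $r_j\geq0$ with $d(x_i,x_j)\leq r_i+r_j$ the closed balls $B(x_j,r_j+\delta)$ have a common point. It is \emph{injective} if one can take $\delta=0$. Injective spaces are complete and geodesic. All actions are by isometries. An action of a discrete group is \emph{proper} if each bounded set meets only finitely many of its translates, counted by group elements. It is \emph{cobounded} if the translates of some bounded set cover the space. A metric space is \emph{proper} if its closed balls are compact.

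Throughout the paper, the pair $(M_0,G_0)$ is of one of two kinds.
\begin{itemize}
\item[(S)] $M_0$ is a symmetric space of noncompact type and $G_0$ is the identity component of its isometry group.
\item[(B)] $M_0$ is a Euclidean building in which each panel of type $s$ lies in exactly $q_s+1$ chambers, with $2\leq q_s<\infty$, and $G_0$ is its group of type-preserving automorphisms.
\end{itemize}
Case (B) includes all thick, locally finite, irreducible Euclidean buildings of dimension at least two, whether or not they come from an algebraic group. We denote by $W$ the finite Weyl group of $M_0$. In case (S) it is the Weyl group of the restricted root system.

\begin{theorem}\label{main}
Let $\Gamma_0$ be a uniform lattice in $G_0$ and let $k\geq0$. The following are equivalent.
\begin{enumerate}
\item $\Gamma_0\times\Z^k$ acts properly and coboundedly on an injective metric space.
\item $G_0\times\R^k$ acts continuously, properly and cocompactly on a proper injective metric space.
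\item $W$ has no irreducible factor of type $E_6$, $E_7$, $E_8$, $F_4$ or $G_2$, and it has at most $k$ factors of type $A_n$ with $n=2$ or $n\geq4$.
\end{enumerate}
\end{theorem}

In case (S) uniform lattices always exist \cite{Borel}, so the theorem also classifies the Lie groups. Since condition (3) does not involve $\Gamma_0$, passing to a subgroup of finite index does not remove the obstruction. In fact, more is true.

\begin{corollary}\label{cor}
None of the following groups acts properly and coboundedly on an injective metric space.
\begin{enumerate}
\item[(a)] A discrete group acting properly and cocompactly on a thick, locally finite building of type $\tilde A_2$ or $\tilde G_2$.
\item[(b)] A finitely generated group quasi-isometric to an irreducible symmetric space of noncompact type whose Weyl group is of type $A_2$, $A_n$ with $n\geq4$, $E_6$, $E_7$, $E_8$, $F_4$ or $G_2$.
\end{enumerate}
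\end{corollary}

Thus a uniform lattice in $\SL_3(\R)$ is a CAT(0) group that is not quasi-isometric to any Helly group.

The two cases (S) and (B) will be treated together, through their flats. For the standard facts in the next definition we refer to \cite{AB,Eberlein,KL}.

\begin{definition}[Marked flats]\label{flats}
In case (S), fix a point $o\in M_0$ and a Cartan subspace $\fa_0$ at $o$. The \emph{marked flats} of $M_0$ are the maps $\fa_0\to M_0$ of the form $a\mapsto g\exp(a)o$, with $g\in G_0$. In case (B), let $\fa_0$ be the Coxeter complex, with a special vertex as origin. The marked flats are the type-preserving isomorphisms of $\fa_0$ onto the apartments of the complete apartment system.

Set
$$M:=M_0\times\R^k,\qquad G:=G_0\times\R^k,\qquad \fa:=\fa_0\times\R^k,\qquad r:=\dim\fa,$$
and let $W$ act trivially on $\R^k$. Each marked flat extends, by the identity of $\R^k$, to an isometric embedding $\varphi:\fa\to M$. The space $M$ is a proper CAT(0) space, and $r$ is the largest dimension of a flat in it. Its marked flats have the following properties.
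\begin{itemize}
\item[(F1)] Any two points of $M$ lie in a common marked flat, and any two points of the visual boundary $\partial M$ lie in the boundary of one. In case (B) the same holds for two chambers, and for a chamber and a point of $\partial M$. By a chamber of $M$ we mean the product of a chamber of $M_0$ with $\R^k$.
\item[(F2)] If a parametrized segment has velocities $a$ and $a'$ in two marked flats, then $a'\in Wa$. The same holds for two asymptotic rays of equal speed.
\item[(F3)] If $\xi,\eta\in\partial M$ are given by the directions $a,a'$ of one marked flat, then $\angle_y(\xi,\eta)\leq\angle(a,a')$ for all $y\in M$.
\end{itemize}
\end{definition}

Condition (3) says that $W$ preserves a sup norm on $\fa$; see Lemma \ref{Weyl}. When it holds, the balls of the resulting distance on $M$ are intersections of horoballs whose centers are pairwise equal, orthogonal or opposite. This gives coarse injectivity by one argument for all types. Conversely, an action of a lattice induces a distance on $M$ that a priori has little symmetry. However, seen from far away, a random flat looks like a $W$-invariant normed space. A dimension bound in the asymptotic cone then forces the norm to be a sup norm.

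Two comments on the hypotheses are in order. Thickness cannot be dropped, since $\Z^2$ is a type-preserving lattice of the Coxeter complex of type $\tilde A_2$. Neither can coboundedness, since every finitely generated group acts properly on the injective hull of its Cayley graph. We do not treat non-reductive Lie groups.

The closest earlier work is that of Haettel and Hoda. The implication $(3)\Rightarrow(2)$ is in \cite{Haettel1} for $\mathrm{GL}_n(\R)$ and for the classical groups not of type $\SL$, and in \cite{Haettel1,Haettel2} for buildings of classical type; see also \cite{CCGHO} for type $\tilde C_n$. Hoda \cite{Hoda} used asymptotic cones to show that the point group of a crystallographic group with an action as in (1) must preserve a sup norm. Haettel's theorem on $\SL_n$ builds on this, by means of permutation matrices normalizing the diagonal subgroup. A torsion-free lattice contains no such elements. To our knowledge, $(1)\Rightarrow(3)$ is new already for lattices in $\SL_3(\R)$ and $\SL_3(\mathbb Q_p)$.

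\subsection*{Examples}
1. The groups $\SL_4(\R)$, $\SL_4(\mathbb C)$ and $\SL_4(\mathbb H)$ have Weyl group of type $A_3$, and satisfy (3) with $k=0$. On $\{a\in\R^4:\sum a_i=0\}$ an invariant sup norm is
$$\max\{|a_1+a_2|,\,|a_1+a_3|,\,|a_1+a_4|\}.$$

2. Exactly three noncompact exceptional simple Lie groups satisfy (3) with $k=0$. They are $F_{4(-20)}$, $E_{6(-14)}$ and $E_{7(-25)}$, with restricted root systems $BC_1$, $BC_2$ and $C_3$. The group $E_{6(-26)}$ has restricted root system $A_2$ and needs $k\geq1$. For all the others, no $k$ works.

3. If $\Gamma_0$ is a uniform lattice in $\SL_3(\R)^m$, irreducible or not, then $\Gamma_0\times\Z^k$ satisfies (1) if and only if $k\geq m$.

\section{Proof of the characterization}

Besides the structure theory recalled above, the proof rests on three known theorems, which we state first.

The first one describes the injective hull \cite{Isbell}; see \cite[Section 3]{Lang}.

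\begin{theorem}[Isbell]\label{Isbell}
For a metric space $(M,d)$, let $E(M)$ be the set of functions $f:M\to\R$ such that $f(x)=\sup_y\,(d(x,y)-f(y))$ for all $x$. With the sup distance, $E(M)$ is injective. The map $x\mapsto d(x,\cdot)$ is an isometric embedding, and the distance from $f$ to $d(x,\cdot)$ is $f(x)$.
\end{theorem}

The second one is the subadditive ergodic theorem \cite{Kingman}.

\begin{theorem}[Kingman]\label{Kingman}
Let $\tau$ be a measure-preserving transformation of a probability space, and let $h_m\geq0$ be integrable functions with $h_{m+n}\leq h_m+h_n\circ\tau^m$. Then $h_m/m$ converges almost everywhere and in $L^1$.
\end{theorem}

The third one follows from \cite[Theorems A and C]{Kleiner}.

\begin{theorem}[Kleiner]\label{Kleiner}
Let $M$ be a proper CAT(0) space with cocompact isometry group, and let $r$ be the largest dimension of a flat in $M$. Then every compact subset of every asymptotic cone of $M$ has topological dimension at most $r$.
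\end{theorem}

We shall use condition (3) in the following form.

\begin{lemma}\label{Weyl}
Condition (3) holds if and only if $\fa$ has a basis $e_1,\dots,e_r$ such that $W$ permutes the vectors $\pm e_i$.
\end{lemma}

\begin{proof}
The groups of types $B_n$ and $D_n$, including $A_1=B_1$ and $A_3=D_3$, act by signed permutations. The group of type $A_n$ does so once a fixed line is added. Hence (3) is sufficient.

Conversely, suppose that such a basis exists. Each reflection of $W$ either changes the sign of one $e_i$, or exchanges some $e_i$ with some $\pm e_j$. In the latter case join $i$ and $j$ by an edge. Then $W$ is a product of reflection groups, one for each component of this graph. Consider a component with $m$ vertices. After changing the signs of some $e_i$ along a spanning tree, its group contains all the permutations of the $m$ basis vectors. So it is of type $B_m$, or of type $D_m$, or it is of type $A_{m-1}$ and fixes a line in the span of these vectors. The fixed space of $W$ has dimension $k$, and (3) follows.
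\end{proof}

\subsection*{The sup distance}
In this subsection we assume (3) and fix a basis as in Lemma \ref{Weyl}. The scalar product for which this basis is orthonormal is $W$-invariant. Hence $\R^k$ and the irreducible summands of $\fa_0$ are mutually orthogonal, and on each summand of $\fa_0$ the scalar product is a multiple of the original one. We may therefore rescale the factors of $M_0$, and change the scalar product on $\R^k$, so that the basis is orthonormal for the CAT(0) metric.

Let $\cP\subset\partial M$ be the set of endpoints of the directions $\pm e_i$ of all marked flats. It is compact and $G$-invariant. For $\xi\in\cP$, let $b_\xi$ be the Busemann function that vanishes at a base point $o$ and decreases towards $\xi$. For a marked flat $\varphi$ set
$$d(\varphi(p),\varphi(p+a)):=\norm a_\infty,$$
where the sup norm is taken in the basis $(e_i)$. By (F1) and (F2), this is a well-defined, symmetric, $G$-invariant function on $M\times M$. We claim that
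\begin{equation}\label{horoballs}
d(x,y)=\max_{\xi\in\cP}\,\big(b_\xi(x)-b_\xi(y)\big).
\end{equation}
Indeed, let $\gamma(t)=\varphi(p+ta)$, with $\gamma(0)=x$ and $\gamma(1)=y$, and let $\xi\in\cP$. By (F1) and (F2), each half of $\gamma$ is asymptotic to a ray with velocity in $\pm Wa$ in a marked flat on which $b_\xi$ is affine with gradient some $\pm e_i$. So the slopes at $\pm\infty$ of the convex function $b_\xi\circ\gamma$ have absolute value at most $\norm a_\infty$. This gives $|b_\xi(x)-b_\xi(y)|\leq\norm a_\infty$. Equality in \eqref{horoballs} is attained at one of the points of $\cP$ in the boundary of $\varphi$.

Thus $d$ is a distance. It is biLipschitz equivalent to the CAT(0) one.

\begin{proposition}\label{Helly}
The space $(M,d)$ is coarsely injective in case (S), and injective in case (B).
\end{proposition}

\begin{proof}
Since balls are compact, it is enough to consider finitely many $x_j$ and $r_j$ with $d(x_i,x_j)\leq r_i+r_j$, provided that the constant does not depend on the family. Let $y$ be a minimum point of
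$$F(x):=\max_j\,\big(d(x,x_j)-r_j\big)=\max_{j,\ \xi\in\cP}\big(b_\xi(x)-b_\xi(x_j)-r_j\big).$$
We have to bound $F(y)$ from above. Call the pair $(j,\xi)$ \emph{active} if it realizes the last maximum at $y$, and set
$$\beta(\xi,\eta):=\inf_M\,(b_\xi+b_\eta)\in[-\infty,0].$$
If $(i,\xi)$ and $(j,\eta)$ are active, then, using $b_\eta(x_j)\geq b_\eta(x_i)-r_i-r_j$, we get
\begin{equation}\label{twoactive}
2F(y)\leq(b_\xi+b_\eta)(y)-(b_\xi+b_\eta)(x_i)\leq(b_\xi+b_\eta)(y)-\beta(\xi,\eta).
\end{equation}
Call $\xi$ and $\eta$ \emph{opposite} if they are joined by a CAT(0) geodesic line. In this case $b_\xi+b_\eta$ attains its infimum on every such line. So $F(y)$ is at most the CAT(0) distance from $y$ to any such line. In what follows, $u_\xi$ is the direction at $y$ of the ray towards $\xi$.

\emph{Case (S).} Let $n=\dim M$. The gradient of $b_\xi$ at $y$ is $-u_\xi$. Both $b_\xi$ and its gradient are jointly continuous in the point and in $\xi$. Since $y$ is a minimum point, $0$ lies in the convex hull of the compact set of active vectors $u_\xi$. By Carath\'eodory's theorem, $0$ is a convex combination of at most $n+1$ of them. Taking the scalar product with the one of largest coefficient, we find active $\xi,\eta$ with
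\begin{equation}\label{obtuse}
\cos\angle_y(\xi,\eta)\leq-1/n.
\end{equation}

By (F1) and (F2), any two points of $\cP$ are given by two vectors among the $\pm e_i$ in one marked flat. By (F3), they are therefore opposite as soon as they are seen under an angle greater than $\pi/2$ from some point. It follows that the set $\mathcal O\subset\cP\times\cP$ of opposite pairs is open, and that it contains every pair satisfying \eqref{obtuse}.

The set $\cP$ is a finite union of compact $G$-orbits, and $G$ is transitive on the opposite pairs whose first entry lies in a given orbit. So $\mathcal O$ is a finite union of open $G$-orbits. These orbits are locally compact, hence their orbit maps are open. Consequently every compact subset of $\mathcal O$ is covered by the translates of finitely many pairs by a compact subset of $G$.

By homogeneity we may assume that $y=o$. The pairs satisfying \eqref{obtuse} then form a fixed compact subset of $\mathcal O$. Each of them is thus joined by a line passing within distance $\delta$ of $o$, where $\delta$ depends only on $M$ and on the basis. By \eqref{twoactive}, $F(y)\leq\delta$.

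\emph{Case (B).} By local finiteness, the continuous map $\xi\mapsto u_\xi$ takes finitely many values on $\cP$, so it is locally constant. By (F1) and (F2), the angle between two of these values is $0$, $\pi/2$ or $\pi$. Let $u_1,\dots,u_m$ be the active ones.

Suppose that no two of them make an angle $\pi$. On the tangent cone at $y$, which is CAT(0), the function $\lambda_l(v):=|v|\cos\angle(v,u_l)$ is the negative of a Busemann function, so it is concave. It is nonnegative at all the $u_i$ and positive at $u_l$. Put $v_1=u_1$, and let $v_i$ be the midpoint of $v_{i-1}$ and $u_i$. Then $\lambda_l(v_m)>0$ for all $l$. A short segment issuing from $y$ in the direction $v_m$ lies in a chamber. By (F1), each $b_\xi$ is affine on it, with slope $-\cos\angle(v_m,u_\xi)$. Hence $F$ initially decreases along this segment, which is a contradiction.

So two active directions make an angle $\pi$. The corresponding rays form a line through $y$, and \eqref{twoactive} gives $F(y)\leq0$.
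\end{proof}

\begin{lemma}\label{hull}
In case (S), the hull $E(M)$ of $(M,d)$ is proper, and $G$ acts on it continuously, properly and cocompactly.
\end{lemma}

\begin{proof}
Let $f\in E(M)$. Proposition \ref{Helly}, applied to the balls $B(x,f(x))$, gives a point $z$ with $d(z,x)\leq f(x)+\delta$ for all $x$. Hence $f(z)\leq\delta$, and so $M$ is $\delta$-dense in $E(M)$.

To prove properness, we note two facts on $\beta$. First, $e^\beta$ is continuous on $\cP\times\cP$. Indeed, $\beta$ is upper semicontinuous, it equals $-\infty$ off $\mathcal O$, and it is continuous on $\mathcal O$ because the orbit maps are open. Second, if $x_t$ is the ray from $o$ to $\xi$, then $(b_\xi+b_\eta)(x_t)$ decreases to $\beta(\xi,\eta)$. For a pair that is not opposite, one sees this by comparing $x_t$ with an asymptotic ray in a flat given by (F1). For an opposite pair, the horospherical decomposition \cite[Section 2.17]{Eberlein} shows that the distance from $x_t$ to a suitable line joining $\eta$ to $\xi$ tends to $0$.

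Now let $f(o)\leq R$, and set $\hat f(\xi):=\inf_x\,(b_\xi(x)+f(x))$. Then $|\hat f|\leq R$. From \eqref{horoballs} and the definition of $E(M)$ we obtain
$$f(x)=\sup_{\eta\in\cP}\big(b_\eta(x)-\hat f(\eta)\big)\qquad\text{and}\qquad \hat f(\xi)+\hat f(\eta)\geq\beta(\xi,\eta).$$
The first formula gives $\norm{f-f'}_\infty\leq\Vert\hat f-\hat f'\Vert_\infty$ for $f,f'\in E(M)$. It also gives
$$\hat f(\xi)\leq b_\xi(x_t)+f(x_t)=\sup_\eta\big((b_\xi+b_\eta)(x_t)-\hat f(\eta)\big).$$
By Dini's theorem, $e^{(b_\xi+b_\eta)(x_t)}$ converges to $e^{\beta(\xi,\eta)}$ uniformly in $\eta$. Together with the second formula, this yields
$$e^{\hat f(\xi)}=\sup_\eta\,e^{\beta(\xi,\eta)}e^{-\hat f(\eta)}.$$
So the functions $\hat f$ with $f(o)\leq R$ are uniformly bounded and equicontinuous. Hence the balls of the complete space $E(M)$ are compact.

On a compact ball, uniform and pointwise convergence agree, so the action of $G$ is continuous. It is proper and cocompact because $M$ is $\delta$-dense in the proper space $E(M)$.
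\end{proof}

\subsection*{Random flats}
In this subsection we no longer assume (3). Let $T\subset\fa_0$ be a $W$-invariant lattice: the coroot lattice in case (S), and the translation subgroup of the affine Weyl group in case (B). We need a probability measure on the marked flats modulo $\Gamma_0$ that is invariant under precomposition by $T$ and by $W$. In case (S) we take the image of the invariant probability measure on $\Gamma_0\backslash G_0$.

In case (B) we use a counting measure, of the kind considered for $\tilde A_2$ buildings in \cite{BCL}. By an \emph{embedding} of a set of chambers of $\fa_0$ we mean a map to the chambers of $M_0$ that preserves the Weyl distance. Every embedding extends to a marked flat \cite[Theorem 5.73]{AB}. The extension is unique on the gallery-convex hull, because a minimal gallery is determined by its ends and its type.

If $Z\subset Z'$ are nonempty finite convex sets of chambers, then all embeddings of $Z$ have the same number of extensions to $Z'$. It suffices to check this when $Z'$ is the convex hull of $Z$ and of a chamber $c'\notin Z$ that is $s$-adjacent to some $c\in Z$. In that case $Z$ lies on one side of the wall between $c$ and $c'$. So the possible images of $c'$ are exactly the $q_s$ other chambers on the $s$-panel of the image of $c$.

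Therefore, given a chamber $c$ of $\fa_0$, there is a measure $\mu_c$ on the marked flats with the following property. For each finite convex $Z\ni c$, the flats extending a given embedding of $Z$ have mass $1/N(Z,c)$, where $N(Z,c)$ is the number of embeddings of $Z$ with a prescribed image of $c$. Count the $\Gamma_0$-orbits of embeddings of $Z$, each weighted by the inverse of the order of its stabilizer. The result is $N(Z,c)$ times the weighted number of orbits of chambers. So $N(Z,c)$ does not depend on $c\in Z$, and $\mu:=\mu_c$ does not depend on $c$. Hence $\mu$ is invariant under $\Gamma_0$ and under the affine Weyl group. It descends to a finite invariant measure modulo $\Gamma_0$, which we normalize.

The next statement is a shape theorem, as in first passage percolation.

\begin{proposition}\label{shape}
Let $\rho:M\times M\to[0,\infty)$ be a symmetric Borel function that satisfies the triangle inequality and is invariant under $\Gamma_0\times\Z^k$. Assume that $\rho$ agrees with the CAT(0) distance up to multiplicative and additive constants. Then there is a $W$-invariant norm $\norm\cdot$ on $\fa$ such that, for a random marked flat $\varphi$ and all $a,b\in\fa$,
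\begin{equation}\label{limit}
\frac1m\,\rho\big(\varphi(ma),\varphi(mb)\big)\longrightarrow\norm{a-b}\qquad\text{in probability.}
\end{equation}
\end{proposition}

\begin{proof}
Let $\Lambda=T\times\Z^k$. For $a=(a_0,z)\in\Lambda$ put
$$h^a_m(\varphi):=\rho\big(\varphi(0),\varphi(ma)\big),\qquad \ell_a:=\limsup_{m\to\infty}h^a_m/m.$$
The sequence $h_m^a$ is subadditive with respect to precomposition by the translation $a_0$. By Theorem \ref{Kingman}, $h^a_m/m\to\ell_a$ in $L^1$. The value $\ell_a(\varphi)$ depends only on the ray $t\mapsto\varphi(ta)$ up to bounded distance. In particular $\ell_a$ is $T$-invariant. We claim that it is almost everywhere constant.

In case (S), $\ell_a$ is a bounded function on $\Gamma_0\backslash G_0$ that is invariant under $\exp\fa_0$. By Mautner's lemma (see \cite{Moore}), as an element of $L^2$ it is invariant under the root subgroups. These generate $G_0$, and the claim follows.

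In case (B) we use Hopf's argument. The function $h_m^{-a}$ is $h^a_m$ composed with the translation by $-ma_0$. Since $\ell_a$ is $T$-invariant, the convergence in $L^1$ gives $\ell_{-a}=\ell_a$ almost everywhere.

Fix a chamber $c$ of $\fa_0$ and put $C_m=\varphi(c+ma_0)$. The chambers $c+ma_0$, with $|m|\leq j$, lie in this order on a minimal gallery. So a sequence $(C_m)_{|m|\leq j}$ is an embedding as soon as its consecutive terms are at the right Weyl distance. Given $C_0$, all these sequences are equally likely. Thus $(C_m)_{m\geq0}$ and $(C_m)_{m\leq0}$ are independent given $C_0$. The first determines $\ell_a$ and the second determines $\ell_{-a}$. Hence $\ell_a(\varphi)=\psi(\varphi(c))$ almost everywhere, for some function $\psi$ on the chambers of $M_0$. Every embedding of a finite set has positive mass, so $T$-invariance gives
$$\psi(\varphi(c))=\psi(\varphi(c+t))\qquad\text{for every marked flat $\varphi$ and every $t\in T$.}$$

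Let $C$ and $C'$ be distinct $s$-adjacent chambers. By thickness there is a third chamber $C''$ on their common panel. Choose $t\in T$ such that the $s$-wall of $c$ separates $c$ from $c+t$. Choose $\varphi$ sending $c$ to $C$ and the $s$-neighbor of $c$ to $C''$. Then $C''$ is the chamber of the panel that is closest to $D:=\varphi(c+t)$. So $C$ and $C'$ are at the same Weyl distance from $D$, and some marked flat sends $c$ to $C'$ and $c+t$ to $D$. We get $\psi(C)=\psi(D)=\psi(C')$. Thus $\psi$ is constant, which proves the claim.

Let $\norm a$ be the almost sure value of $\ell_a$. It is the limit of the expectations of $h^a_m/m$. By the invariance of the measure, $\norm\cdot$ is subadditive, symmetric and $W$-invariant on $\Lambda$. It is homogeneous for positive integers and comparable with the Euclidean norm. So it extends to a $W$-invariant norm on $\fa$.

For $a,b\in\Lambda$, the left side of \eqref{limit} has the same law as $h_m^{b-a}/m$, so \eqref{limit} holds. Since $\rho$ is Lipschitz up to an additive constant, \eqref{limit} extends first to $\mathbb Q\Lambda$ and then to $\fa$.
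\end{proof}

\subsection*{Proof of Theorem \ref{main}}
Proposition \ref{Helly} and Lemma \ref{hull} show that (3) implies (2). Restricting the action shows that (2) implies (1).

Assume that $\Gamma:=\Gamma_0\times\Z^k$ acts properly and coboundedly on an injective space $(X,d_X)$. Fix $p\in X$ and a compact set $D\subset M$ with $\Gamma D=M$. Set
$$\rho(x,y):=\max\{d_X(\gamma p,\gamma'p)\;:\;\gamma,\gamma'\in\Gamma,\ x\in\gamma D,\ y\in\gamma'D\}.$$
For each $x\in M$ choose $\gamma$ with $x\in\gamma D$, and put $\iota(x):=\gamma p$. By the \v Svarc--Milnor lemma, $\iota:M\to X$ is a quasi-isometry. Moreover $\rho(x,y)-d_X(\iota(x),\iota(y))$ is bounded. So Proposition \ref{shape} applies to $\rho$ and gives a $W$-invariant norm $\norm\cdot$ on $\fa$. We shall prove that it is a sup norm in some basis. The linear isometries of a sup norm are signed permutations, so (3) will follow from Lemma \ref{Weyl}.

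The unit vectors with a unique supporting functional are dense in the unit sphere. If, up to sign, at most $r$ functionals arise in this way, then the norm is the maximum of their absolute values, and we are done. Otherwise there are such unit vectors $v_0,\dots,v_r$ whose functionals are distinct up to sign. An equality $\norm{v_i\pm v_j}=2$ would give a common supporting functional for $v_i$ and $\pm v_j$. Hence, for some $\varepsilon\in(0,1)$,
$$\norm{v_i\pm v_j}\leq2-2\varepsilon\qquad\text{for all }i\neq j.$$

From these vectors we construct a cube of dimension $r+1$, in the way in which cells of injective hulls arise in \cite{Dress}. By \eqref{limit} there are marked flats $\varphi_m$ and positive numbers $\theta_m\to0$ with the following property. The distances between the points
$$p_{i,m}^\pm:=\iota\big(\varphi_m(\pm mv_i)\big),$$
divided by $m$, differ by at most $2\theta_m$ from the distances between the vectors $\pm v_i$.

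Let $Q=[-\varepsilon,\varepsilon]^{r+1}$, with the sup distance. We claim that there is an $m$-Lipschitz map $\Phi_m:Q\to X$ such that
\begin{equation}\label{cube}
d_X\big(\Phi_m(t),p^\pm_{i,m}\big)\leq m\,(1\pm t_i+\theta_m)\qquad\text{for all $t\in Q$ and all $i$.}
\end{equation}
Well-order $Q$ and suppose that $\Phi_m(s)$ is defined for all $s$ preceding $t$. We must choose $\Phi_m(t)$ in the balls prescribed by \eqref{cube} and in the balls $B(\Phi_m(s),m\norm{t-s}_\infty)$. For any two of these balls, the distance between the centers is at most the sum of the radii. For two balls of the first kind, this holds by the choice of $\varepsilon$ and $\theta_m$. For one of each kind, it holds by \eqref{cube} at $s$. For two of the second kind, it holds by the triangle inequality in $Q$. Since $X$ is injective, the claim follows.

Pass to an ultralimit $X_\omega$ of the pointed spaces $(X,d_X/m,p^+_{0,m})$. We obtain points $p_i^\pm$ with $d(p_i^+,p_i^-)=2$, and a $1$-Lipschitz map $\Phi:Q\to X_\omega$ with $d(\Phi(t),p_i^\pm)\leq1\pm t_i$. By the triangle inequality these inequalities are equalities. So $\Phi$ is one-to-one, and $X_\omega$ contains a topological cube of dimension $r+1$. But $X_\omega$ is biLipschitz equivalent to an asymptotic cone of $M$. This contradicts Theorem \ref{Kleiner}.
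\qed

\subsection*{Proof of Corollary \ref{cor}}
In both cases the group acts properly and cocompactly on the corresponding space $M_0$. For (b) this follows from the quasi-isometric rigidity theorem of Kleiner and Leeb \cite{KL}. So a subgroup $\Gamma$ of finite index maps onto a uniform lattice $\Gamma_0$ of $G_0$ with finite kernel.

Suppose that the group acts properly and coboundedly on an injective space. Then so does $\Gamma$. The function $\rho$, defined from $\Gamma$ as above, is $\Gamma_0$-invariant, and the preceding proof applies without change. It gives (3) with $k=0$, which fails for the listed types.
\qed

\end{document}
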